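\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CZ}{{\mathcal Z}}
\def\:{\colon}

\begin{document}

\title{The components of Severi varieties on weak del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible components of Severi varieties on weak del Pezzo surfaces, in every linear system and every genus above an absolute constant. All extra components come from covers of the surface.
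\end{abstract}
\maketitle

\section{Introduction}

The Severi problem asks for the irreducible components of the variety of integral curves of geometric genus $g$ in a linear system on a surface. We study it over the complex numbers.

Harris \cite{Har86} proved that this variety is irreducible for the plane. The same holds for Hirzebruch surfaces \cite{T07}, and Christ, He and Tyomkin \cite{CHT22,CHT23} extended Harris's degeneration theorem to arbitrary characteristic for the plane, and to a class of toric surfaces. On del Pezzo surfaces, Testa \cite{Tes09} settled the case of rational curves. In the opposite direction, Tyomkin \cite{T14} found a toric surface whose Severi variety has an extra component, made of curves that lift to a double cover. Lang and Tyomkin \cite{LT} turned this construction into a lower bound for the number of components on any toric surface, and expected the bound to be sharp for sufficiently ample polarizations.

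We prove that covers account for all components on any weak del Pezzo surface, hence on any Gorenstein del Pezzo surface, once the genus exceeds an absolute constant. There is no condition on the linear system or on the number of nodes. We know of no such classification in the literature for the non-toric surfaces of this class.

Harris's proof has a degeneration step and a monodromy step. For the first we push the curves towards a smooth anticanonical curve. The difficulty is that limits may contain multiple $(-1)$- and $(-2)$-curves, along which the space of stable maps is singular. We never determine these parts of the limit, and use a logarithmic two-form to control the rest. For the second step we show that, if the curves lift to no cover, then it does not matter which of their nodes are smoothed. Finally, we join any two components by a chain of components of bounded genus. As in \cite{Tes09}, this is done by breaking curves into pieces of small degree.

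\section{The classification}

Let $S$ be a weak del Pezzo surface, i.e., a smooth projective surface with $-K$ nef and big. The {\em degree} of a curve $C$ is $-K.C$. The integral curves of degree zero are the $(-2)$-curves. Let $S^\circ$ be their complement, and $S\to X$ their contraction. The group $\pi_1(S^\circ)$ is abelian of order at most $9$, cf. \cite{MZ88}. Indeed, by the Lefschetz theorem it is a quotient of the fundamental group of a smooth anticanonical curve, and a cover of degree $n$ multiplies $K^2$ by $n$.

Let $\beta$ be a nef and big class, and $V_g(\beta)\subset|\beta|$ the variety of integral curves of geometric genus $g$. These curves lie in the complement $U_\beta$ of the $(-2)$-curves orthogonal to $\beta$. A subgroup $\Lambda\subseteq\pi_1(U_\beta)$ defines an \'etale cover $\phi\:U_\Lambda\to U_\beta$. It extends to a finite cover of the surface obtained by contracting $S\setminus U_\beta$, and the minimal resolution $S_\Lambda\supseteq U_\Lambda$ of this cover is again a weak del Pezzo surface. A {\em lift} of $\beta$ is a nef class $\beta'$ on $S_\Lambda$, orthogonal to the curves in $S_\Lambda\setminus U_\Lambda$, with $\phi_*\beta'=\beta$.

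\begin{theorem}\label{thm:main}
There is an absolute constant $g_0$ such that, for all $S$, $\beta$ and $g\ge g_0$, the irreducible components of $V_g(\beta)$ are in bijection with the pairs $(\Lambda,\beta')$, where $\Lambda\subseteq\pi_1(U_\beta)$ is a subgroup and $\beta'$ is a lift of $\beta$ to $S_\Lambda$ with $p_a(\beta')\ge g$, taken up to deck transformations. In particular, $V_g(\beta)$ is irreducible for $g_0\le g\le p_a(\beta)$ whenever $U_\beta$ is simply connected, e.g., if $S$ is a del Pezzo surface.
\end{theorem}

\begin{theorem}\label{thm:deg}
For $g\ge2$, the closure of every component of $V_g(\beta)$ contains a component of $V_{g-1}(\beta)$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:deg}}

\subsection{Curves in $|\beta|$}
A {\em family} will mean the closure $W$, in its linear system, of a positive-dimensional component of a Severi variety of $S$. We write $\beta$, $a$, $g$ for its class, degree and genus, and $\CM(W)$ for the corresponding component of the space of stable maps. We use the following standard deformation theory, see \cite[\S2]{CH98} and \cite{DS17}.

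(F1) In degree $a\ge1$, every component of a Severi variety has dimension $a+g-1$. By the Hodge index theorem, the only family of degree one is $|-K|$, and the only class with $a\le2$ and $p_a\ge2$ is $-2K$; in both cases $K^2=1$.

(F2) A general member of a family is immersed. Its normal bundle has degree $a+2g-2$, so its deformations separate subschemes of length $a-1$. Thus, if $a\ge2$, the evaluation map is a submersion along it, and it avoids any given point and is transverse to any given curve. If $a\ge3$, its branches are pairwise transverse. If $a\ge4$, it is nodal and each node sweeps out $S$.

(F3) Suppose that a stable map embeds a neighborhood of each node with transverse branches, and that its restriction to each component is non-constant and has normal sheaf with $H^1=0$. Then it is unobstructed, and its nodes can be smoothed independently. Likewise, if $C\subset S$ is reduced with immersed components of positive degree, then any set of singular points of $C$ can be smoothed while the others deform equigenerically, and such deformations form a smooth germ.

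A {\em marking} of such a curve $C$ is a set $M$ of nodes for which the normalization of $C$ away from $M$ is connected. Smoothing $M$ gives a family $W(C,M)$. If $C$ is nodal, then every family containing $C$ has this form.

Fix a smooth curve $D\in|-K|$, and a two-form $\Omega$ with divisor $-D$. The curve $D$ is elliptic and lies in $S^\circ$.

\subsection{Divisors in a family}

\begin{lemma}\label{lem:tail}
Let $\CC\to B$ be a family of nodal curves over a smooth base, smooth off a smooth divisor $B_0$ and topologically trivial along it, and let $f\:\CC\to S$ be a morphism. Let $T$ be a rational tail of degree zero in a fiber over $B_0$, attached to a component $Z$ at a point $q$. If the map to $S$ from the total space of the components $Z$ over $B_0$ is a submersion at $q$, then $f(T)$ is a point.
\end{lemma}
\begin{proof}
Otherwise $f(T)$ consists of $(-2)$-curves, and so misses $D$. Contract the tails. We get a smooth germ at $q$ and a meromorphic map $\Phi$ from it to $S\setminus D$. The closed form $\Phi^*\Omega$ extends holomorphically and has rank at most two. By hypothesis, its restriction to the hypersurface over $B_0$ is non-zero at $q$. Its kernel is therefore a smooth foliation transverse to this hypersurface. The map $\Phi$ is constant on the leaves, and its restriction to the hypersurface is holomorphic. So $\Phi$ is holomorphic, a contradiction.
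\end{proof}

After a blow-up and an alteration, any irreducible subvariety of the boundary of $\CM(W)$ is dominated by such a $B_0$.

\begin{lemma}\label{lem:div}
Let $g\ge2$, and let $f\:C\to S$ be a map in $\CM(W)$ lying over a general point of a prime divisor of $W$. Let $q\in C$ be a node.

{\rm(i)} If $q$ is non-separating, then $f_*C=C_1+T$, where $C_1$ is general in a family of genus $g-1$ and $\deg T=0$.

{\rm(ii)} If $q$ separates $C$ into parts of positive genus and degree, then $f_*C=C_1+C_2+T$, where $(C_1,C_2)$ is general in a product of two families whose genera add up to $g$, and $\deg T=0$.

If moreover $f(q)\in S^\circ$, then $T=0$, and $C$ is the normalization of $f(C)$ with two points glued.
\end{lemma}
\begin{proof}
By (F1), the images of connected curves of arithmetic genus $h$ and degree $e>0$ depend on at most $e+h-1$ parameters. Equality forces a single component of positive degree, which has genus $h$ and is mapped birationally; the rest consists of rational trees of degree zero. Applying this to the normalization of $C$ at $q$ gives (i) and (ii).

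Suppose $f(q)\in S^\circ$. Then the trees through $q$ are contracted. So are the other trees, by Lemma~\ref{lem:tail} (if $\deg C_i=1$, then $C_i\subset S^\circ$). The two preimages of $q$ cannot lie on one contracted tree, because a small deformation of an immersed branch is a disc. Stability now excludes all trees.
\end{proof}

In case (i) with $f(q)\in S^\circ$ we call $f$ a {\em nodal degeneration} of $W$. Its branches at $q$ are transverse: this is (F2) if $a\ge3$, and for $\beta=-2K$ the image has $\delta$-invariant one. We will prove that every family of genus at least two has a nodal degeneration.

\begin{lemma}\label{lem:krull}
Suppose that $f\in\CM(W)$ embeds a neighborhood of a node $q$ with transverse branches, and that the image cycle is reduced near $f(q)$. Then, near a corresponding point of the normalization of $W$, the locus where $q$ persists is given by one equation. The same holds when the surface varies in a smooth family near $f(q)$.
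\end{lemma}
\begin{proof}
The two branches meet a small sphere around $f(q)$ in two circles. For curves close to $f$, the nearby circles bound an annulus in the normalization. A normal variety is locally irreducible, so this is true for all general curves near our point. The image of the annulus is a deformation $xy=s$ of a node, and the bounded function $s$ extends holomorphically.
\end{proof}

\subsection{Limits along the anticanonical curve}\label{sec:lim}
Let $W$ be a family of genus $g\ge1$. Let $\CS\to\AAA^1_t$ be the blow-up of $S\times\AAA^1$ along $D\times0$. Its special fiber is $S\cup P$, where $P$ is ruled over $D$. Put $D_\infty=S\cap P$. Then $P\setminus D_\infty$ is the total space of $N=\CO_D(D)$, and its zero section $D_0$ is the limit of $D\times t$. The limit of $\Omega$ on $P$ is $\Omega_P=dx\wedge d\eta/\eta$, where $dx$ is the residue of $\Omega$ and $\eta$ is a fiber coordinate.

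Take the closure of the set of triples $(C,C\cap D,t)$, with $C\in W$ general and $t\ne0$, in the product of the relative Chow variety of $\CS$ with $|\beta_D|$. Let $\CW$ be its normalization. Every component $\CZ$ of the special fiber of $\CW$ has dimension $a+g-1$. Let $f\:(C,p_1,\dotsc,p_a)\to S\cup P$ be the stable limit over a general point of $\CZ$, where the $p_i$ are the limits of the intersection points with $D$. Call a component of $C$ {\em visible} if it is neither contracted nor mapped into $D_0\cup D_\infty$.

\begin{lemma}\label{lem:forms}
There is an isomorphism $v\mapsto\omega_v$ from the tangent space of $\CZ$ to $H^0(C,\omega_C(\sum p_i))$ with the following properties. On a visible component, $\omega_v$ is the pull-back of the contraction of $\Omega$ or $\Omega_P$ with the displacement of the image along $v$. The residue at $p_i$ is the velocity of $f(p_i)$.
\end{lemma}
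\begin{proof}
After a base change we have a family of stable maps over the product of a germ of $\CZ$ and a disc with coordinate $s$, where $t=s^e$. The pull-back of $\Omega$ from $S$ is a logarithmic form with poles along the $p_i$ and $\{s=0\}$. Extend $v$ so that $v(s)=0$, lift it locally to a logarithmic vector field, contract, and restrict to $C$. This defines $\omega_v$. If $\omega_v$ vanishes on the visible components and has no residues at the $p_i$, then neither the cycle nor the point of $|\beta_D|$ moves to first order. At a general point of $\CZ$ this gives $v=0$. Both spaces have dimension $a+g-1$.
\end{proof}

We record five facts about these limits.

(a) By the proof, a section of $\omega_C$ vanishing on the visible components is zero. So the invisible components form rational trees, and are contracted. The residues at the $p_i$ are arbitrary with sum zero, so the points $f(p_i)$ are distinct. Every visible component in $P$ meets $D_0$; hence it contains a marked point and is mapped birationally. It is either a ruling or dominates $D$. In the latter case we call it a {\em sheet}.

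(b) On a visible component, $\omega_v$ has poles only at the $p_i$ and over $D_\infty$. The residue at a point over $D_\infty$ is $\pm w\nu$, where $w>0$ is the contact order and $\nu$ is the velocity of the image point. The sign depends only on whether the component maps to $S$ or to $P$.

(c) Holomorphic forms on a component extend by zero to sections of $\omega_C$. Hence the components of positive genus have distinct images, and are \'etale over the normalizations of their images.

(d) In the dual graph, collapse each maximal contracted tree to a vertex. Let $\gamma$ be a simple cycle, or a simple path joining two sheets. {\em Then $\gamma$ alternates between sheets and visible components in $S$. Each of the latter moves, and its two nodes on $\gamma$ have distinct images.}

Indeed, choose a section with residues $\pm1$ at the nodes of $\gamma$ and $0$ at the other nodes on visible components. By (b), the nodes of $\gamma$ lie over $D_\infty$ and have $\nu\ne0$. So $\gamma$ contains no ruling. If it passed through a contracted tree, every branch attached to that tree would have non-zero residue. There would be only two such branches, contradicting stability. The remaining assertions follow by comparing signs of residues.

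(e) For any $1\le j\le g$, we may choose $\CZ$ so that $C$ contains points $x_1,\dotsc,x_j$ on sheets and $x_{j+1},\dotsc,x_g$ on components in $S$, with $H^0(\omega_C(-\sum x_i))=0$.

Indeed, the space of members of $W$ with $g$ marked points maps to $|\beta_D|\times S^g$. The two spaces have equal dimension, and the kernel of the differential consists of holomorphic forms vanishing at the $g$ points. So the map is dominant. Fix a general point of $|\beta_D|$, and let $j$ of the points tend to general points of $P$, and the others to general points of $S$. By a dimension count, the limit is a general point of some $\CZ$, at which these conditions are transverse.

\subsection{Genus two}

\begin{proposition}\label{prop:two}
A family $W$ of genus two has a nodal degeneration. If $a\ge3$, then $W$ also contains $C_1+C_2$, with $(C_1,C_2)$ general in a product of two families.
\end{proposition}
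\begin{proof}
If $a=2$, then $W=|-2K|$ defines a double cover of a quadric cone, and a general plane tangent to the branch curve gives a nodal degeneration. Assume $a\ge3$, and take $j=2$ in (e). Subcurves containing no sheet then have arithmetic genus zero. By (d), $C$ is obtained by attaching rational tails to one of the following cores:
\begin{enumerate}
\item a sheet of genus two;
\item a sheet of genus one, met twice by a moving rational component $Z$ in $S$;
\item two sheets of genus one, joined by such a component $Z$.
\end{enumerate}

{\em Case} (1). The sheet is given by a cover $\pi\:\Sigma\to D$ and a section $\eta$ of $\pi^*N(\mathfrak p)$, where $\mathfrak p$ is the divisor of poles. The degree $a'$ of this bundle is the number of marked points on $\Sigma$. We have $a'\ge3$: this is clear if $\mathfrak p\ne0$, and otherwise $a'=a$ by (b). By Lemma~\ref{lem:forms}, $\Sigma$ moves in $a'+1$ parameters while $\pi_*\mathfrak p$ and the other components stay fixed. The space of triples $(\pi,\mathfrak p,\eta)$ with given $\pi_*\mathfrak p$ is a vector bundle of rank $a'-1$ over a finite cover of a two-dimensional Hurwitz space. So our sheets fill one of its components.

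Let $D_1\to D$ be the maximal \'etale subcover of $\pi$, and let $n\ge2$ be the degree of $\Sigma\to D_1$. The genus two covers with given $D_1$ and $n$ form an irreducible family \cite{GK87}. Hence $\pi$ specializes to each of the following nodal covers, with the node over a general point:
\begin{itemize}
\item a cyclic \'etale cover of $D_1$ of degree $n$, with points $p$ and $\tau p$ glued, where $\tau$ generates the deck group;
\item $D_1$ glued at one point to a connected \'etale cover of $D_1$ of degree $n-1$.
\end{itemize}
On both curves $H^1(\pi^*N(\mathfrak p))=0$, so every section is a limit.

A general section defines a reduced curve with transverse branches at the node. To see this on the first curve, note that the sections on its normalization that are invariant under a given non-trivial translation span at most $a'/2<a'-1$ dimensions. This gives reducedness. It also shows that the differences $\eta-\tau^*\eta$ span at least two dimensions, so one of them has a simple zero at $p$. On the second curve, the bundle has degree at least two on one component, and there we can prescribe the value and the derivative at the node.

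By Lemma~\ref{lem:krull}, the node persists along a divisor of $\CW$. By (d), this divisor is not in the special fiber. The curves near our point do not contain $D$, so for small $t\ne0$ we get a divisor of $W$. Its node is close to $D$, hence in $S^\circ$. Lemma~\ref{lem:div} gives a nodal degeneration from the first curve, and $C_1+C_2$ from the second.

{\em Cases} (2) {\em and} (3). Project $f$ to $S$ and forget the $p_i$. Mark one general point on $Z$, so that the core is a stable pointed curve. To a one-pointed stable map we associate its stabilized domain $C^\flat$ together with the image cycle in $C^\flat\times S$. This is a proper map, and it sends the one-pointed space over $\CM(W)$ onto a variety of dimension $a+2$. In that variety, the locus where both nodes of the core persist has a component $\Gamma$ of dimension at least $a$ through our point.

A general point of $\Gamma$ is the graph of a map $C^\flat\to S$, plus vertical rational cycles over smooth points of $C^\flat$. We count parameters using (F1).
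\begin{itemize}
\item The image of a genus one component is not rational, since its limit contains $D$. So this component has at most as many parameters as its degree, with equality only if it is mapped birationally.
\item The rational component is a $k$-fold cover of a curve of degree $e$, and $e\ge2$ since the limit contains $f(Z)$. With the marked point, it has at most $(e-1)+(2k-2)+1\le ke$ parameters.
\item A vertical cycle of degree $e>0$, together with its position on $C^\flat$, has at most $e-1$ parameters. (The position can vary freely only if the cycle contains the image of the rational component.)
\item The nodes and the vertical cycles of degree zero have no parameters.
\end{itemize}
The total is at most $a$, so equality holds throughout. Thus there are no vertical cycles of positive degree, the components are general and independent, and $k=1$ or $e=2$. Lemma~\ref{lem:tail} excludes vertical cycles of degree zero. Hence $C^\flat\to S$ lies in $\CM(W)$ and satisfies (F3).

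In case (2), smoothing one node gives a nodal degeneration. If $k=1$, the image is already of the form $C_1+C_2$. If $k>1$, degenerate the $k$-fold cover so that one copy of the rational curve splits off as a tail, away from the two nodes. The tail is a free curve, so the map is still unobstructed. Smoothing the rest and keeping the tail gives $C_1+C_2$.

In case (3), smoothing one node gives the maps $C_1\cup_xC_2$, where the $C_i$ are general in families of genus one and classes $\beta_i$. It remains to find a nodal degeneration, and we reduce this to case (1). Since $a\ge3$, we have $x\notin D$. As in (e), the space of these triples $(C_1,C_2,x)$ dominates $|\beta_{1,D}|\times|\beta_{2,D}|\times S$. Fix general $C_i\cap D$, and let $x$ tend to a general point of $P$. Each $C_i$ acquires a sheet through this point, and the limit cycle is reduced on $P\setminus D_\infty$.

Consequently, smoothings of $C_1\cup_xC_2$ have a connected piece of genus two near a compact subset of $P\setminus D_\infty$. As in Lemma~\ref{lem:krull}, this holds for all general curves near the limit point in $\CW$. So it holds for the general stable limit on any component $\CZ$ through this point. By (a) and (d), that limit has a sheet of genus two.
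\end{proof}

\subsection{Higher genus}
Let $g\ge3$. We construct a nodal degeneration by induction on $g$, which will prove Theorem~\ref{thm:deg}. We first find a divisor as in Lemma~\ref{lem:div}.

Take $j=1$ in (e). Then $C$ has exactly one sheet, of genus one. Project to $S$, forget the $p_i$, and stabilize. The result $f\in\CM(W)$ consists of components of positive genus, which satisfy (c), and of {\em clusters}. A cluster is a maximal connected union of rational components, or a node joining components of positive genus. By (d), clusters are trees, and two points at which a cluster meets the same component of positive genus have distinct images.

Let $F$ be a connected component, through $f$, of the fiber of the normalization of $\CM(W)$ over $W$. We claim that the components of positive genus, their maps, and their attaching points are constant along $F$. This condition is closed. To see that it is open, let $Z$ be such a component and $Z'$ the nearby component specializing to it. Then $Z'$ has the same image as $Z$, so its limit consists of $Z$ and contracted trees, each meeting $Z$ once. Thus $Z'$ is also \'etale over the normalization of its image. Its nodes lie over singular points of the fixed reduced curve $f(C)$, and so cannot collide. By stability, the limit of $Z'$ contains no tree. This proves the claim.

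Since $g>1$, some cluster has two attaching points $q,q'$. Near $F$, let $\Theta$ be the sum of the boundary divisors given by the nodes on the path from $q$ to $q'$, including the ends. For two-pointed curves of genus zero, $\psi_1+\psi_2$ is the divisor of nodes separating the two points. Hence $\CO(\Theta)|_F$ is the tensor product of the tangent lines at $q,q'$ to the components of positive genus, and it is numerically trivial. By the negativity lemma \cite[Lemma~3.39]{KM98}, some component of $\Theta$ is not contracted in $W$. Lemma~\ref{lem:div} applies to it.

If the node is non-separating and maps to $S^\circ$, we are done. Otherwise, we may assume that $C_1$ has genus $g_1$ with $2\le g_1<g$, and all its attaching points map to $(-2)$-curves or to $C_2$. By induction, specialize $C_1$ to a nodal degeneration, keeping $C_2$ general. The new node is non-separating and maps to $S^\circ\setminus C_2$. By Lemma~\ref{lem:krull} it persists along a divisor of $W$, and Lemma~\ref{lem:div} completes the proof.\qed

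\subsection{Splitting}

\begin{lemma}\label{lem:split}
If $g\ge2$ and $a\ge4$, then $W=W(R+H,M)$, where $(R,H)$ is general in a product of two families and $M\subseteq R\cap H$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:deg} and Proposition~\ref{prop:two}, $W$ contains a transverse union $C_1+C_2$. Suppose a stable limit over it has $n$ nodes over $C_1\cap C_2$. By Lemma~\ref{lem:krull}, they persist on a locus of dimension at least $a+g-1-n$. This locus consists of curves $R+H$ with $g(R)+g(H)\le g-n+1$. By (F1), equality holds and $(R,H)$ is general.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Covers}\label{sec:cov}
For a general member $C$ of a family, let $\Lambda(C)\subseteq\pi_1(S^\circ)$ be the image of the fundamental group of the normalization of $C\cap S^\circ$. Put $A(C)=\pi_1(S^\circ)/\Lambda(C)$. We call $C$ and its family {\em primitive} if $A(C)=0$.

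Assume $a\ge4$. By (F2), $\Lambda(C)$ contains the meridians of the $(-2)$-curves that meet $C$. So it defines a cover $\phi$ of $U_\beta$ with group $A(C)$, and $C$ lifts to a curve $C'$ that is primitive on the corresponding weak del Pezzo surface.

A node $r$ of $C$ with ordered branches has a class $\sigma(r)\in A(C)$, which compares the lifts of the two branches. Smoothing $r$ divides $A(C)$ by $\sigma(r)$. Every $\sigma\ne0$ is the class of a node, because $C'.\sigma C'>0$ by the Hodge index theorem. Since $|A(C)|\le9$, every generating set of $A(C)$ contains one with at most three elements. In particular, smoothing at most three nodes makes $C$ primitive.

The next lemma is a Lefschetz property in the sense of Koll\'ar \cite{Kol}.

\begin{lemma}\label{lem:lef}
Let $Y\to S$ be a generically finite dominant map from an irreducible surface. The preimage of a general member of a primitive family of degree at least $4$ is irreducible.
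\end{lemma}
\begin{proof}
Otherwise, by Galois theory, a general member lifts to a fixed non-trivial finite cover of $S$. The evaluation map is a submersion, so the cover is \'etale along the lifted curve $C'$, and $C'^2>0$. Let $\psi\:Y'\to X$ be the map from a resolution of the cover. The effective divisor $Q=K_{Y'}-\psi^*K_X$ misses $C'$, so its support is negative definite.

If $Q\ne0$, then some component $E$ has $Q.E<0$. Then $K_{Y'}.E<0$, and $E$ is a $(-1)$-curve. The equality $-1=Q.E+\psi^*K_X.E$ forces $\psi$ to contract $E$. Blowing down such curves, we reach $Q=0$. So the cover is \'etale over $S^\circ$, contradicting primitivity.
\end{proof}

\subsection{Monodromy on the nodes of $R+H$}\label{sec:mon}
Let $(R,H)$ be general in a product of two families, with $\deg R\ge10$. Let $\phi$ be the cover with group $A=A(R)$, and $R'$ a lift of $R$. The group $A$ permutes the components of $\phi^{-1}(H)$ transitively, and the stabilizer is the image $A_H$ of $\Lambda(H)$. Fix a base point $m\in R\cap H$. Every $u\in R\cap H$ lifts to a point of $R'$. The component of $\phi^{-1}(H)$ through this point, compared with the one for $m$, gives a coset $c(u)\in A/A_H$.

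\begin{lemma}\label{lem:mon}
The monodromy group on the nodes of $R+H$ contains the transposition of any two points of $R\cap H$ with the same coset.
\end{lemma}
\begin{proof}
Let $H'$ be a component of $\phi^{-1}(H)$. Vary $(H,H')$ equisingularly over an irreducible curve $B$, and let $\CH\to B$ be the family of normalizations of the $H'$. Choose $R$ general with respect to $B$. By Lemma~\ref{lem:lef}, the normalized preimage $R^*$ of $R'$ in $\CH$ is irreducible. By (F2), each branch point of $R^*\to B$ comes from a single simple tangency of $R$ and $H$, and gives a transposition.

The orbits of the normal subgroup generated by these transpositions define a factorization $R^*\to B'\to B$, with $B'\to B$ \'etale. There are finitely many candidates for $B'$, independent of $R$. The preimage of $R'$ in the irreducible surface $\CH\times_BB'$ is reducible unless $B'=B$. So $B'=B$ by Lemma~\ref{lem:lef}. A transitive group generated by transpositions is the symmetric group.
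\end{proof}

We also need a local observation. Take three branches $L_1,L_2,L_3$ through an ordinary triple point. Glue $L_1$ to $L_2$ and deform this node to $xy=\epsilon$, where $\epsilon$ is a coordinate on the deformation space (F3). The two intersection points with $L_3$ are the roots of an equation of the form $x^2-cx+\epsilon=0$, up to units, where $c$ vanishes at the origin. The discriminant has non-zero differential, so the monodromy transposes these two nodes.

Now move $H$ so that $m$ tends to a branch of a node $r$ of $R$. A second point $u\in R\cap H$ tends to the other branch, and $\sigma(r)\in c(u)$. By (F2), no other incidence occurs. Together with Lemma~\ref{lem:mon}, this gives the following rule.

\smallskip
$(*)$ {\em Let $M\ni m$ be a marking of $R+H$. Let $r$ be a node of $R$, and let $u\ne m$ be a point of $R\cap H$ with $\sigma(r)\in c(u)$. Moving a mark from one of $r,u$ to the other, if that one is unmarked, does not change $W(R+H,M)$. For each $r$ there is such a $u$.}
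\smallskip

If $R$ is primitive and $\deg H\ge4$, the same rule holds for any node of $H$ and any $u\ne m$: move $R$ through that node.

\begin{lemma}\label{lem:prim}
Suppose that $W=W(R+H,M)$ is primitive, $M\subseteq R\cap H$, and $g(R)+|M|\ge6$. Then, keeping $H$, we may arrange that $R$ is primitive, and that $|M|=1$ or $R$ is smooth.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:deg}, replace $R$ by a curve of genus at most one with some nodes marked. There are now at least four marks besides a base mark $m\in R\cap H$. Let $A_0\subseteq A$ be generated by the classes of the marked nodes of $R$. Since $W$ is primitive, $A$ is generated by $A_0$, $A_H$, and the cosets of the marks in $R\cap H$.

Suppose $A_0\ne A$. If $m$ is the only mark in $R\cap H$, then some marked node of $R$ is not needed to generate $A_0$, and we move its mark to $R\cap H$ by $(*)$. Now some mark $u\ne m$ in $R\cap H$ has $c(u)\not\subseteq A_0$. Choose a node of $R$ with class in $c(u)\setminus A_0$. It is unmarked, and moving the mark from $u$ to it enlarges $A_0$.

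So we reach $A_0=A$. Smooth the marked nodes of $R$, which makes $R$ primitive. Then move further marks from $R\cap H$ to nodes of $R$ as long as possible, and smooth these too.
\end{proof}

\begin{proposition}\label{prop:parent}
There is a constant $g_1$ such that a primitive family of genus at least $g_1$ is contained in at most one family of each genus.
\end{proposition}
\begin{proof}
If $g$ is large, so is $a$, since $a^2\ge\beta^2\ge2g-2$. Among the splittings of Lemma~\ref{lem:split}, choose one with $\min(\deg R,\deg H)$ maximal. If both degrees are at least $10$, let $R$ have the larger genus. Otherwise let $H$ have degree less than $10$, so that its genus is bounded. In both cases Lemma~\ref{lem:prim} applies, and we make the choice it provides.

We claim that $H$ is smooth or has degree at least $4$. Suppose not; then $H^2>0$. The curve $R$ is a smoothing of a union $R_1+R_2$ of general members of two families. For $g(R)\ge2$ this is Lemma~\ref{lem:split}. Otherwise $|M|>1$ and $R$ is smooth. As the monoid of nef classes is finitely generated, the class of $R$ is then a sum of two non-zero nef classes. We may assume that neither is a proper multiple of a conic class, so that both have integral general members.

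Let $\deg R_1\ge\deg R_2$. Since $H$ meets $R_2$, by Lemma~\ref{lem:mon} we may assume that a mark lies in $R_2\cap H$. Smoothing such marks gives a splitting in the classes of $R_1$ and $R_2+H$. This contradicts maximality and proves the claim.

Thus $R+H$ is nodal. Also $R.H\ge2$: otherwise, by the Hodge index theorem, $H$ is a conic and $R$ a section, and $g=0$. By Lemma~\ref{lem:mon} and $(*)$, all markings of $R+H$ of a given size define the same family. Any family containing $W$ contains $R+H$, and so comes from a marking.
\end{proof}

\subsection{Chains of families of bounded genus}

\begin{proposition}\label{prop:chain}
There is a constant $g_2$ such that any two families of genus at most two, in the same big class of degree at least $4$, are joined by a chain of families of genus at most $g_2$ in which consecutive members are nested.
\end{proposition}
\begin{proof}
Call two families {\em equivalent} if they are joined by a chain of bounded genus; all bounds below depend only on $S$. Consider sums of general members of families, in the given class and with bounded total genus. Such a sum is connected. Its markings by spanning trees give equivalent families, since we can pass between trees by adding and removing one node at a time. By (F3), the following operations preserve the equivalence class of the sum:
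\begin{enumerate}
\item replacing a subsum of bounded degree, or a connected subsum with $p_a\le1$, by a general member of its linear system;
\item smoothing one node between two components;
\item replacing a component of degree at least $4$ by a general member of a nested family of bounded genus.
\end{enumerate}

By \cite[Corollary~1.7]{KMc}, the nef cone of $S$ is spanned by finitely many classes $\rho_j$ of families of rational curves. Fix such families. There is a finite set $\Gamma\ni0$ of nef classes such that every nef class has the form $\gamma+\sum x_j\rho_j$, with $\gamma\in\Gamma$ and $x_j\in\ZZ_{\ge0}$. A {\em standard curve} is the sum of a general member of $|\gamma|$ and of $x_j$ general members of the $j$th family, for each $j$. Its total genus is bounded.

The algebra of the nef monoid is a finitely presented module over the polynomial ring in the $\rho_j$. So any two expressions for one class are related by successive replacements of subexpressions of bounded degree. By (1), standard curves of the same class are interchangeable, and the sum of two standard curves can be replaced by one. Call a component {\em small} if it has degree at most $3$ or $p_a\le1$. By (1), a small component can be replaced by a standard curve.

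It remains to show that a given family is equivalent to a standard curve. Among the equivalent sums $E+R$, with $E$ standard and $R$ zero or integral of genus at most two, choose one with $\deg R$ minimal. Suppose $R\ne0$. Then $R$ is not small, and by (3) we may assume that it has genus two. By Lemma~\ref{lem:split}, we can replace it by $R_1+R_2$, with both genera at most two. Choose such a replacement with $\deg R_1$ minimal.

By minimality of $\deg R$, the curve $R_1$ is not small. So it splits in turn as $R_3+R_4$. As $R_1^2>0$, we may assume that $R_4$ meets $R_2$. By (2), (3) and Theorem~\ref{thm:deg}, we can replace $R_4+R_2$ by one component of genus at most two. This contradicts the choice of $R_1$.
\end{proof}

\subsection{The components of $V_g(\beta)$}
The constants $g_1,g_2$ can be chosen independently of $S$. Indeed, weak del Pezzo surfaces form a bounded family, the nef cone is locally constant on a stratification of its base, and free rational curves deform to nearby surfaces; so noetherian induction applies. Assume $g_1\ge4$, and put $g_3=\max(g_1,g_2+3)$ and $g_0=2g_3$. Let $g_0\le g\le p_a(\beta)$.

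We first show that $\beta$ contains exactly one primitive family of genus $g$. Let $V$ be a family in $\beta$ of genus at most $g_2$. By \S\ref{sec:cov}, it lies in a primitive family $V'$ of genus between $g_1$ and $g_3$. By Proposition~\ref{prop:parent}, $V'$ lies in a unique family $W_V$ of genus $g$. Two choices of $V'$ come from two markings of a general member of $V$, and some marking of genus $g$ contains both. So $W_V$ depends only on $V$, and it is the same for nested families. By Proposition~\ref{prop:chain}, it is the same for all $V$ of genus one. Such $V$ exist by Theorem~\ref{thm:deg}, and $W_V$ is primitive.

Now let $W$ be any primitive family of genus $g$. By Theorem~\ref{thm:deg}, $W=W(C,M)$ for a general member $C$ of a family $V$ of genus one. A suitable subset of $M$ gives a primitive family of genus $g_1$ between $V$ and $W$. Hence $W=W_V$.

Finally, let $W$ be an arbitrary family of genus $g$. By \S\ref{sec:cov}, it determines a subgroup $\Lambda\subseteq\pi_1(U_\beta)$. It lifts to a primitive family on $S_\Lambda$, uniquely up to deck transformations, and the class of that family is a lift of $\beta$. Conversely, a lift $\beta'$ with $p_a(\beta')\ge g$ contains exactly one primitive family of genus $g$. By (F2), its general member lies in $U_\Lambda$ and is invariant under no non-trivial deck transformation. So it maps birationally to $S$. By (F1), the images fill a component of $V_g(\beta)$, whose subgroup is $\Lambda$. The two constructions are mutually inverse.\qed

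\section{Final remarks}

\subsection{A non-toric example}
Let $(\ZZ/3)^2$ act on $\PP^2$ by the cyclic permutation of the coordinates and by $\mathrm{diag}(1,\zeta,\zeta^2)$, where $\zeta$ is a primitive cube root of unity. The quotient $X$ has $K^2=1$, Picard group $\ZZ K$, and four singular points of type $A_2$. The non-trivial covers of its smooth locus come from $\PP^2$ and from four copies of the cubic $xyz=w^3$.

Let $\beta=-mK$ and $g_0\le g\le p_a(\beta)$. If $3\nmid m$, then $V_g(\beta)$ is irreducible. If $m=3k$, then it has six components for $g\le\binom{k-1}2$, five for $\binom{k-1}2<g\le3\binom k2+1$, and one for larger $g$.

\subsection{Small genus}
The bound in Theorem~\ref{thm:deg} is sharp: on the resolution of the surface above, every singular anticanonical curve is reducible. Theorem~\ref{thm:main} fails in genus zero, because of the twelve nodal cubics through eight general points. We have not computed $g_0$, and the proof does not classify the components for $0<g<g_0$.

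\subsection{Non-Gorenstein surfaces}
The degeneration argument needs a smooth anticanonical curve, so it does not apply to the surface of \cite{T14}, which is not Gorenstein. Some hypothesis on the surface is necessary: the toric surfaces associated to kites in \cite{LT} carry, in arbitrarily large genus, components that are not distinguished by covers.

\end{document}
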